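\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{que}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Cl}{\operatorname{Cl}}

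\begin{document}

\title[Galois groups over projective curves]{On the Galois groups of \'etale covers of projective curves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14H30, 14G17 (Primary) 20D06, 20E06 (Secondary)}
\keywords{Galois cover, fundamental group, stable reduction, finite simple groups}

\begin{abstract}
Let $G$ be an Alternating group or a finite simple classical group whose degree or dimension exceeds a bound depending only on the prime $p$. We prove that in every genus $g\geq 2$, all but finitely many smooth projective curves in characteristic $p$ have a connected \'etale $G$-Galois cover. Every such curve which is not defined over $\Fb$ has all of these groups as Galois groups, whatever its $p$-rank. These results follow from a structure theorem: the fundamental group of such a curve surjects onto the profinite completions of explicit amalgams of finite groups. In particular, a subgroup of index bounded in terms of $p$ surjects onto the free profinite group of rank two.
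\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>0$. For a smooth connected $k$-curve $X$, write $\pi_A(X)$ for the set of finite quotients of the \'etale fundamental group $\pi_1(X)$. When $X$ is affine, this set is described by Abhyankar's Conjecture, proved by Raynaud and Harbater (\cite{Ray94}, \cite{Har94}). The Inertia Conjecture and its generalizations ask further which inertia groups can appear at the missing points. In the most general form, due to Das (\cite[Question 6.2]{Das}), a tame cover of the projective curve is given and one tries to enlarge it by a wild one. For instance, \cite[Proposition 9.1]{Das} starts from an everywhere unramified cover with a prescribed group. As is observed there, the existence of such covers is poorly understood. This is the problem that we study.

\begin{que}\label{que_main}
Let $X$ be a smooth projective connected $k$-curve of genus $g\geq 2$. Which finite groups belong to $\pi_A(X)$?
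\end{que}

See \cite{PS} for a survey. The groups of order prime to $p$ are the same as in characteristic $0$ (Grothendieck), and the $p$-groups are governed by the $p$-rank of $X$ (Shafarevich). For groups with a normal Sylow $p$-subgroup there is a criterion in terms of generalized Hasse--Witt invariants (\cite{PaS}). None of this applies to a non-abelian simple group of order divisible by $p$. In characteristic $0$ every finite simple group occurs over every curve of genus $\geq 2$, because the surface group has a free quotient of rank two. Stevenson and Sa\"{\i}di obtained free quotients in characteristic $p$ by deforming covers of singular curves (\cite{Ste}, \cite{Sai97}). It follows that a given simple group occurs over a dense open subset of the moduli space $M_g$. That method says nothing about the members of a complete family of smooth curves, and for $g\geq 3$ there are complete curves through every point of $M_g$.

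We show that for the simple groups of large rank the complement of this open set is finite. Call $X$ \emph{constant} if it is obtained by base change from a curve over $\Fb$.

\begin{theorem}\label{intro_simple}
(Theorem \ref{thm_simple}) For every prime $p$ there is an integer $n(p)$ with the following property. Let $n\geq n(p)$ and let $G$ be one of the following groups.
\begin{enumerate}
\item The Alternating group $A_n$;
\item the Symmetric group $S_n$, provided that $p$ is odd;
\item a finite simple classical group of dimension $n$ over any finite field, of any characteristic.
\end{enumerate}
Then for every $g\geq 2$, all but finitely many smooth projective connected $k$-curves of genus $g$ have a connected \'etale $G$-Galois cover. Every exception is a constant curve.
\end{theorem}

The bound $n(p)$ depends neither on the genus nor on the field over which $G$ is defined. Our second result concerns all finite groups at once.

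\begin{theorem}\label{intro_large}
(Theorem \ref{thm_large}) For every prime $p$ there is an integer $c(p)$ such that the following hold for all $g\geq 2$.
\begin{enumerate}
\item If $X$ is a non-constant smooth projective connected $k$-curve of genus $g$, then an open subgroup of $\pi_1(X)$ of index at most $c(p)$ surjects onto the free profinite group of rank two.
\item Let $G$ be any finite group generated by $d\geq 2$ elements. For all but finitely many smooth projective connected $k$-curves $X$ of genus $g$, there is a connected \'etale cover $X'\to X$ of degree at most $c(p)(d-1)$ with $G\in\pi_A(X')$.
\end{enumerate}
\end{theorem}

Both results are deduced from Theorem \ref{thm_structure}. It says that for a non-constant curve $X$, the set $\pi_A(X)$ contains every finite quotient of an amalgam
\[
\bigl((V\rtimes C)\times\Z/M\bigr)*_V(N\rtimes V),
\]
where $M$ is any integer prime to $p$ and $(V,C,N)$ belongs to a finite list depending only on $p$.

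The idea is that a family of curves which never degenerates still has an \'etale cover which does. Sa\"{\i}di proved that on a complete non-isotrivial family the $p$-rank of some prime-to-$p$ cover must drop (\cite[Theorem 6.6]{Sai03}). Tamagawa used drops of the $p$-rank in his specialization theorem and to construct covers with singular reduction (\cite{TamF}, \cite{TamR}). These works rest on Raynaud's theta divisor (\cite{Ray82}), and Section \ref{sec_bad} follows their strategy. In \cite{Sai03} the covers have large degree, and a Torelli theorem for Prym varieties is needed. We replace these ingredients by a lemma on torsion points and a degree computation. The resulting cover has its group inside $\F_p\rtimes\F_p^\times$, or equal to $A_4$ if $p=2$, in every genus. We then modify this cover along one vertical piece of its stable reduction. Finally, an argument with permutations shows that a single such piece is enough to produce all the groups in Theorem \ref{intro_simple}.

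We do not know whether the finite sets of exceptions are empty, and we do not treat the groups of Lie type of small rank.

The paper is arranged as follows. Section \ref{sec_notation} fixes the notation and defines the amalgams. In Section \ref{sec_bad} we construct the covers with bad reduction, and in Section \ref{sec_patch} we use them to prove the structure theorem. Section \ref{sec_groups} is purely group theoretic. The main theorems are proved in Section \ref{sec_main}. In Section \ref{sec_inertia} we return to covers with prescribed inertia.

\section{Notation and Conventions}\label{sec_notation}

\begin{enumerate}
\item $p$ is any prime, including $2$. A \emph{curve} is smooth, projective and connected over an algebraically closed field of characteristic $p$, unless it is called nodal or stable. Curves are counted up to isomorphism.
\item We put $q=p$ if $p$ is odd, and $q=4$ if $p=2$.
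\item We put $\ell=5$ if $p\neq 5$, and $\ell=3$ if $p=5$.
\item $\cM$ is the fine moduli scheme over $\Fb$ of curves of genus $g$ with a level $\ell$ structure. It is finite over $M_g$. So the geometric fibre of the universal curve at a point of $\cM$ is constant if and only if that point is closed.
\end{enumerate}

We use the following facts from \cite[Expos\'es IX and X]{SGA1}.

\begin{enumerate}
\item[(F1)] For a proper scheme over a complete discrete valuation ring, restriction to the closed fibre is an equivalence on finite \'etale covers.
\item[(F2)] The fundamental group of a proper scheme is unchanged by an extension of the algebraically closed base field. In a proper flat family with geometrically reduced and connected fibres, the specialization maps between geometric fundamental groups are surjective. In a smooth proper family they are isomorphisms on the maximal prime-to-$p$ quotients.
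\item[(F3)] For a curve $X$ of genus $g$, the group $\pi_1(X)$ is topologically finitely generated. Its maximal abelian prime-to-$p$ quotient is $\prod_{l\neq p}\Z_l^{2g}$.
\item[(F4)] The fundamental group of a connected projective nodal curve is the free profinite product of the fundamental groups of its normalized components and of $b$ copies of $\widehat{\Z}$. Here $b$ is the first Betti number of the dual graph.
\end{enumerate}

\begin{definition}\label{def_type}
A \emph{type} is a triple $\tau=(V,C,N)$ of one of the following two kinds.
\begin{enumerate}
\item $V$ and $C$ are trivial and $N=\Z/\ell$.
\item $V$ is the additive group of $\F_q$, $C$ is a non-trivial subgroup of $\F_q^\times$ acting on $V$ by multiplication, and $N$ is a simple $\F_\ell[V]$-module with non-trivial action.
\end{enumerate}
We write $D=V\rtimes C$. For an integer $M\geq 1$ prime to $p$, we define the discrete group
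\[
\Lambda_\tau(M)=(D\times\Z/M)*_V(N\rtimes V).
\]
\end{definition}

For a given $p$ there are only finitely many types. The group $\Lambda_\tau(M)$ is obtained from $\Lambda_\tau(1)$ by adjoining an element $a$, subject only to the relations $a^M=1$ and $[a,D]=1$. In particular, it is a quotient of $\Lambda_\tau(M')$ when $M$ divides $M'$. For the type of the first kind it is the free product $\Z/M*\Z/\ell$.

\section{Constructing Covers with Bad Reduction}\label{sec_bad}

We begin with a lemma on abelian varieties. Its method, which decomposes theta functions under a group of torsion points, is familiar from the counting of torsion points on theta divisors (see \cite{APPS}).

\begin{lemma}\label{lem_torsion}
Let $(J,\Theta)$ be a principally polarized abelian variety over an algebraically closed field of characteristic $p$, and let $m$ be prime to $p$. Let $E$ be an effective divisor algebraically equivalent to $j\Theta$, where $j<m^2$. Then some point of $J[m]$ does not lie on $E$.
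\end{lemma}

\begin{proof}
Choose a translate $\Theta_0$ of $\Theta$ which does not meet $J[m]$, and put $L=[m]^*\cO(\Theta_0)$. The group $J[m]$ acts on $L$ by translations, and the decomposition of $H^0(J,L)$ into eigenspaces is
\[
H^0(J,L)=\bigoplus_{\alpha\in\operatorname{Pic}^0(J)[m]}H^0(J,\cO(\Theta_0)\otimes\alpha).
\]
Since the polarization is principal, each $\cO(\Theta_0)\otimes\alpha$ is isomorphic to $\cO(\Theta_0+b)$ for some $b\in J[m]$. So each eigenspace is a line, spanned by a section with divisor $[m]^*(\Theta_0+b)$. This divisor does not meet $J[m]$, because $0\notin\Theta_0+b$. The kernel of the restriction map
\[
H^0(J,L)\to H^0(J[m],L|_{J[m]})
\]
is stable under $J[m]$, so it is a sum of eigenspaces. Hence it is zero.

Every line bundle algebraically equivalent to $\cO(\Theta)$ is defined by a translate of $\Theta$. As $m^2-j\geq 1$, we can therefore add $m^2-j$ translates of $\Theta$ to $E$ so as to obtain the divisor of a non-zero section of $L$. This section does not vanish on all of $J[m]$.
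\end{proof}

Let $X$ be a curve of genus $g\geq 2$ with Jacobian $(J,\Theta)$ and absolute Frobenius $F$. Let $B$ be the cokernel of $\cO_X\to F_*\cO_X$. Raynaud proved the following (\cite[Th\'eor\`eme 4.1.1 and Proposition 1.8.1]{Ray82}). The set of $L\in J$ with $H^0(X,B\otimes L)\neq 0$ is the support of an effective divisor $\Theta_B$ which is algebraically equivalent to $(p-1)\Theta$.

\begin{lemma}\label{lem_ordinary}
Every curve $X$ of genus $g\geq 2$ carries a non-trivial line bundle $L$ with $L^{q-1}\cong\cO_X$ such that the Frobenius map
\[
H^1(X,L^{p^i})\to H^1(X,L^{p^{i+1}})
\]
is bijective for all $i\geq 0$.
\end{lemma}

\begin{proof}
Let $L$ be non-trivial of order prime to $p$. The exact sequence
\[
0\to L\to F_*L^p\to B\otimes L\to 0
\]
shows that the kernel of $H^1(X,L)\to H^1(X,L^p)$ is $H^0(X,B\otimes L)$. Both spaces have dimension $g-1$. So this map is bijective if $L\notin\Theta_B$.

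Let $\Theta'$ be a translate of $\Theta$ which passes through $0$. If $p$ is odd, apply Lemma \ref{lem_torsion} to $E=\Theta_B+\Theta'$ and $m=p-1$. This is possible since $p<(p-1)^2$, and the bundle $L$ so obtained satisfies $L^p\cong L$. If $p=2$, apply the lemma to $E=\Theta_B+[-1]^*\Theta_B+\Theta'$ and $m=3$. Then neither $L$ nor $L^2\cong L^{-1}$ lies on $\Theta_B$.
\end{proof}

\begin{proposition}\label{prop_bad}
Let $S$ be a curve over $\Fb$ with geometric generic point $\bar\eta$. Let $f\colon\cX\to S$ be a smooth proper non-isotrivial family of curves of genus $g\geq 2$. Then there are a closed point $s\in S$, a non-trivial subgroup $C\subset\F_q^\times$ and a surjection
\[
\rho\colon\pi_1(X_{\bar\eta})\to\F_q\rtimes C
\]
which does not factor through a specialization map $\pi_1(X_{\bar\eta})\to\pi_1(X_s)$.
\end{proposition}

\begin{proof}
Choose $L$ on $X_{\bar\eta}$ as in Lemma \ref{lem_ordinary}, and let $c$ be its order. We may replace $S$ by a finite cover. So we assume that $f$ has a section and that the $c$-torsion of the relative Jacobian is a constant group scheme. Then $L$ extends to a line bundle $\cL$ on $\cX$ with $\cL^c\cong\cO_{\cX}$, and $\cL$ has order exactly $c$ on every fibre. The algebra $\bigoplus_{i\bmod c}\cL^i$ defines an \'etale cover $\cZ\to\cX$ with group $C=\mu_c\subset\F_q^\times$. The geometric fibres of $\cZ\to S$ are connected.

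Put $\cP=\cL$ if $p$ is odd, and $\cP=\cL\oplus\cL^2$ if $p=2$. This summand of the algebra is stable under the $p$-th power map. The sheaf $\cE=R^1f_*\cP$ is locally free, and its formation commutes with base change.

We claim that $\deg\cE<0$. Put $\lambda=\deg f_*\omega_{\cX/S}=-\deg R^1f_*\cO_{\cX}$. The Hodge line bundle is ample on the minimal compactification of the moduli space of principally polarized abelian varieties (\cite[Theorem V.2.3]{FC}). By Torelli's theorem the Jacobians of our family define a non-constant map from $S$ to that space. So $\lambda>0$. For $0<i<c$ we have $f_*\cL^i=0$, and the Leray spectral sequence gives
\begin{align*}
\chi(\cX,\cL^i)&=-\deg R^1f_*\cL^i-(g-1)\chi(\cO_S),\\
\chi(\cX,\cO_{\cX})&=\lambda-(g-1)\chi(\cO_S).
\end{align*}
The left hand sides are equal by the Riemann--Roch theorem on the surface $\cX$, since $\cL$ is numerically trivial. Thus $\deg R^1f_*\cL^i=-\lambda$, and the claim follows.

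Frobenius induces a linear map $F_S^*\cE\to\cE$. It is an isomorphism at $\bar\eta$ by the choice of $L$. Its determinant is a section of $(\det\cE)^{1-p}$, a line bundle of positive degree. So the determinant vanishes at some closed point $s$. Let $K$ be the fraction field of $\widehat{\cO}_{S,s}$. An embedding of the residue field of $\bar\eta$ in $\overline K$ fixes a specialization map.

For a geometric point $x$ of $S$, Artin--Schreier theory identifies $H^1(Z_x,\F_p)$ with the Frobenius invariants of $H^1(Z_x,\cO)$. Let $H_x$ be the group of Frobenius invariants of the summand $H^1(X_x,\cP)$. It is the isotypic component of $H^1(Z_x,\F_p)$ belonging to a faithful simple $\F_p[C]$-module of order $q$, and this module does not depend on $x$. We have $\dim_{\F_p}H_x\leq\operatorname{rank}\cE$, with equality if and only if Frobenius is bijective on $H^1(X_x,\cP)$. Hence $\dim H_s<\dim H_{\bar\eta}$.

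So some simple submodule $U\subset H_{\bar\eta}$ is not contained in the image of $H^1(Z_s,\F_p)$. It defines a connected \'etale cover $Y\to Z_{\bar\eta}$ with group $U^\vee$. As $U$ is stable under $C$, the cover $Y\to X_{\bar\eta}$ is Galois. By the Schur--Zassenhaus theorem its group is $U^\vee\rtimes C\cong\F_q\rtimes C$. By the choice of $U$, this cover does not come from $X_s$.
\end{proof}

\section{Constructing Covers by Patching}\label{sec_patch}

In this section we enlarge the cover given by Proposition \ref{prop_bad}. The following set-up is in force until the end of Proposition \ref{prop_patch}.

\begin{notation}\label{not_local}
Let $R=\Fb[[t]]$, with fraction field $K$ and closed point $s$. Let $\cX$ be a smooth proper $R$-curve whose geometric fibres are connected of genus $\geq 2$. Let $\Gamma=V\rtimes A$ be a finite group, where $A$ has order prime to $p$, and $V$ is an elementary abelian $p$-group which is a minimal normal subgroup of $\Gamma$. Let $Y\to X_{\overline K}$ be a connected \'etale $\Gamma$-Galois cover which does not come from an \'etale cover of $X_s$. After a finite extension of $R$, we assume that this Galois cover is defined over $K$ and that $Y$ has a stable model $\cY$ over $R$. The action of $\Gamma$ extends to $\cY$.
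\end{notation}

We first describe the closed fibre $Y_s$. Descriptions of this kind go back to \cite{Ray90}.

\begin{lemma}\label{lem_fibre}
We have $Y_s=Y_0\cup T_1\cup\dots\cup T_h$, with the following properties.
\begin{enumerate}
\item $Y_0$ is a smooth $\Gamma$-stable irreducible component, and the stabilizer in $\Gamma$ of each closed point of $Y_0$ is $V$.
\item The $T_i$ are pairwise disjoint connected nodal curves, permuted by $\Gamma$. Each of them meets $Y_0$ in exactly one point.
\item $H^1(T_i,\F_\ell)^V=0$ for all $i$, and $H^1(T_i,\F_\ell)\neq 0$ for some $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (F1) and (F2), the cover $Z=Y/V$ extends to an \'etale $A$-Galois cover $\cZ\to\cX$ with connected closed fibre $Z_s$. A finite morphism between curves of genus $\geq 2$ extends to their stable models (\cite[Proposition 4.4]{LL}). So we have a $\Gamma$-equivariant morphism $\cY\to\cZ$. It factors through the normalization $\cY'$ of $\cZ$ in the function field of $Y$. The map $\cY\to\cY'$ is proper and birational. Since $\cY'$ is normal, this map has connected fibres and is an isomorphism outside finitely many closed points of $\cY'$.

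Let $\xi$ be the generic point of $Z_s$. As $V$ is abelian, all the points of $\cY'$ above $\xi$ have the same inertia group $I\subset V$. As $\Gamma$ fixes $\xi$, the group $I$ is normal in $\Gamma$. If $I$ were trivial, then $\cY'\to\cZ$ would be \'etale by purity of the branch locus, and $Y$ would come from $X_s$. So $I=V$.

It follows that there is only one point above $\xi$, that $V$ acts trivially on its residue field, and that this field is purely inseparable over that of $\xi$. The fibres of $Y'_s\to Z_s$ are $V$-orbits, so this map is bijective. Thus $Y_s\to Z_s$ has connected fibres.

Let $Y_0$ be the unique component of $Y_s$ which dominates $Z_s$. Its normalization is purely inseparable over $Z_s$, hence maps bijectively to $Z_s$. So $Y_0$ has no node, it has the same genus as $Z$, and $Y_0\to Z_s$ is bijective. Since $A$ acts freely on $Z_s$, we obtain (1). Let the $T_i$ be the one-dimensional fibres of $Y_s\to Z_s$, with their reduced structure. Then (2) holds.

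By (2) there is a decomposition of $V$-modules
\[
H^1(Y_s,\F_\ell)=H^1(Y_0,\F_\ell)\oplus\bigoplus_iH^1(T_i,\F_\ell).
\]
By (F2), the space $H^1(Y_s,\F_\ell)^V$ injects into $H^1(Y,\F_\ell)^V=H^1(Z,\F_\ell)$, which has dimension $2g(Z)$. The summand $H^1(Y_0,\F_\ell)$ is fixed by $V$ and already has this dimension. So $H^1(T_i,\F_\ell)^V=0$ for all $i$.

Finally, we have $g(Y)=g(Y_0)+\sum_ip_a(T_i)$, while $g(Y)>g(Z)=g(Y_0)$ by the Riemann--Hurwitz formula. So some $T_i$ has positive arithmetic genus. Then $H^1(T_i,\F_\ell)\neq 0$ by (F4).
\end{proof}

\begin{proposition}\label{prop_patch}
There is a simple $\F_\ell[V]$-module $N$ with non-trivial action such that every finite quotient of $\Lambda=\Gamma*_V(N\rtimes V)$ belongs to $\pi_A(X_{\overline K})$.
\end{proposition}

\begin{proof}
Choose $T=T_i$ with $H^1(T,\F_\ell)\neq 0$, and let $y$ be the point where $T$ meets $Y_0$. The stabilizer of $T$ in $\Gamma$ is $V$, and it fixes $y$. By Lemma \ref{lem_fibre}(3) and Maschke's theorem, there is a $V$-equivariant surjection from $\pi_1(T,y)$ onto a simple $\F_\ell[V]$-module $N$ with non-trivial action. Let $\widetilde T\to T$ be the corresponding connected \'etale $N$-Galois cover, with a point $\tilde y$ above $y$. Each element of $V$ has a unique lift to $\widetilde T$ which fixes $\tilde y$. So $N\rtimes V$ acts on $\widetilde T$, and the stabilizer of $\tilde y$ is $V$.

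Let $G$ be a finite quotient of $\Lambda$. We are free to replace $G$ by a larger finite quotient. An amalgam of finite groups is virtually free (\cite[II.2.6]{Trees}), hence residually finite. So we may assume that $\Gamma$ and $N\rtimes V$ inject into $G$. We may also assume that the retraction $\Lambda\to\Gamma$ which kills $N$ factors through $G$. Let $G_0$ be the kernel of $G\to\Gamma$. Then
\begin{equation}\label{eq_intersections}
G_0\cap\Gamma=1,\qquad G_0\cap(N\rtimes V)=N.
\end{equation}

Let $Y^*$ be the union of $Y_0$ and of those $T_j$ which are not in the $\Gamma$-orbit of $T$. Then $Y_s$ is obtained by gluing $Y^*$ and the induced curve $\Gamma\times_VT$ transversally along the orbit of $y$, which is $\Gamma/V$ on both sides.

Now consider the curves $G\times_\Gamma Y^*$ and $G\times_{N\rtimes V}\widetilde T$. The point $[1,y]$ of the first and the point $[1,\tilde y]$ of the second are smooth points with the same stabilizer $V$. Glue the two curves transversally along the $G$-orbits of these points. We obtain a nodal curve $W_s$ with an action of $G$. It is connected, because $Y^*$ and $\widetilde T$ are connected and $G$ is generated by $\Gamma$ and $N\rtimes V$. By (\ref{eq_intersections}), the group $G_0$ acts freely on the two curves, with quotients $Y^*$ and $\Gamma\times_VT$ respectively. Therefore $W_s\to Y_s$ is a connected \'etale $G_0$-Galois cover, and it is equivariant for $G\to\Gamma$.

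By (F1) this cover lifts to an \'etale cover $\mathcal W\to\cY$. An element of $G$ with image $\gamma\in\Gamma$ defines an isomorphism $W_s\to\gamma^*W_s$ of \'etale covers of $Y_s$. By (F1) again, this isomorphism lifts uniquely. So $G$ acts on $\mathcal W$, compatibly with the action of $\Gamma$ on $\cY$. The scheme $\mathcal W$ is proper and flat over $R$, with reduced and connected closed fibre. Hence $W=\mathcal W_{\overline K}$ is connected.

The composite $W\to Y\to X_{\overline K}$ is \'etale of degree $|G|$. The group $G$ acts on $W$ over $X_{\overline K}$. This action is faithful, since $G_0$ acts freely on $W$ and $G/G_0=\Gamma$ acts faithfully on $Y$. So $W\to X_{\overline K}$ is Galois with group $G$.
\end{proof}

We can now prove the structure theorem. The first of the two cases in its proof is the degeneration argument of \cite{Ste} and \cite{Sai97}.

\begin{theorem}\label{thm_structure}
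Let $X$ be a non-constant curve of genus $g\geq 2$. Then there is a type $\tau$ such that, for every $M$ prime to $p$, the group $\pi_1(X)$ surjects onto the profinite completion of $\Lambda_\tau(M)$.
\end{theorem}

\begin{proof}
By (F3) there are only finitely many surjections from $\pi_1(X)$ onto a given finite group. A filtered inverse limit of non-empty finite sets is non-empty. So it is enough to show that every finite quotient of $\Lambda_\tau(M)$ lies in $\pi_A(X)$. We may also allow $\tau$ to depend on $M$. Indeed, take a sequence $M_1\mid M_2\mid\cdots$ of integers prime to $p$ such that every integer prime to $p$ divides one of them. Some type occurs for infinitely many $M_i$, and this type works for all $M$.

With a level structure, $X$ defines a non-closed point of $\cM$. The closure of this point contains an irreducible subvariety of dimension one. By (F2) we may replace $X$ by the geometric generic fibre over that subvariety. By the stable reduction theorem, $X$ is then the geometric generic fibre of a non-isotrivial family of stable curves $\cX\to S$, where $S$ is a smooth projective curve over $\Fb$.

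Suppose first that some fibre $X_s$ is singular. We claim that the free product in (F4) has at least two non-trivial factors. Otherwise, since $g\geq 2$, one component has genus $g$, the others are rational, and the dual graph is a tree. This tree has at least two vertices, so one of its leaves is a rational component. This contradicts stability. Each non-trivial factor surjects onto every cyclic group of order prime to $p$. So every finite quotient of $\Z/M*\Z/\ell$ is a quotient of $\pi_1(X_s)$, and hence of $\pi_1(X)$ by (F2). This is the assertion for the type of the first kind.

Suppose now that $\cX\to S$ is smooth. Let $s$ and $\rho\colon\pi_1(X)\to D=V\rtimes C$ be as in Proposition \ref{prop_bad}, where $V=\F_q$. By (F3), the induced surjection onto the cyclic group $C$ can be completed to a surjection onto $A=C\times\Z/M$. Together with $\rho$ it gives a homomorphism
\[
\pi_1(X)\to\Gamma=D\times\Z/M=V\rtimes A.
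\]
The image maps onto $A$. Its order is divisible by $|V|$, so it contains the normal Sylow $p$-subgroup $V$. Thus the homomorphism is surjective. It does not factor through $\pi_1(X_s)$, since $\rho$ does not. Also $V$ is a simple $\F_p[C]$-module. So over $R=\widehat{\cO}_{S,s}$ we are in the situation of Notation \ref{not_local}. Proposition \ref{prop_patch} gives the assertion for a type $(V,C,N)$ of the second kind.
\end{proof}

\section{Alternating and Classical groups as quotients of the amalgams}\label{sec_groups}

We will often use an elementary fact. If two sets $\Omega_1$, $\Omega_2$ of size $\geq 3$ have a point in common, then $\Alt(\Omega_1)$ and $\Alt(\Omega_2)$ generate $\Alt(\Omega_1\cup\Omega_2)$.

\begin{lemma}\label{lem_Delta}
For every type $\tau$, the group $\Lambda_\tau(1)$ acts transitively by even permutations on a finite set $\Delta$ with $|\Delta|>1$, in such a way that $D$ fixes a point $o\in\Delta$.
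\end{lemma}

\begin{proof}
Let $\Delta$ be the disjoint union of a point $o$, fixed by $D$, and the induced $D$-set $D\times_V(N\setminus\{0\})$. Identify the $V$-stable subset $\{o\}\cup(1\times(N\setminus\{0\}))$ with $N$, where $o$ corresponds to $0$. Let $N$ act by translations on this subset, and trivially on its complement. This defines an action of $N\rtimes V$ which agrees on $V$ with the action of $D$. The resulting action of $\Lambda_\tau(1)$ is transitive.

The group $N$ has odd order, so it acts by even permutations. It remains to consider $D$, for a type of the second kind. As $N$ is simple, $V$ acts on it through a group of order $p$, and this group acts freely on $N\setminus\{0\}$. So $N\setminus\{0\}$ consists of $(|N|-1)/p$ isomorphic $V$-orbits. This number is even. For odd $p$ this holds because $|N|$ is odd, and for $p=2$ because $|N|=5$. Hence $\Delta\setminus\{o\}$ consists of an even number of copies of one $D$-set.
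\end{proof}

The next result is our criterion for a group to be a quotient of the amalgams.

\begin{proposition}\label{prop_criterion}
Let $h\geq 0$, and let $e\geq 1$ be prime to $p$. There is an integer $n_0=n_0(p,e,h)$ with the following property. Let $\Omega$ be a finite set with $|\Omega|\geq n_0$, and let $\Omega_0\subset\Omega$ have at most $h$ elements. Let $G$ be a group generated by a subgroup $\Alt(\Omega)$ and an element $u$, where $u^e=1$ and $u$ centralizes $\Alt(\Omega\setminus\Omega_0)$. Then for every type $\tau$, the group $G$ is a quotient of $\Lambda_\tau(M)$ for some $M$ prime to $p$.
\end{proposition}

\begin{proof}
As there are finitely many types, we may fix $\tau$. Let $\Delta$ and $o$ be as in Lemma \ref{lem_Delta}. Put $w=6pe$, and choose two distinct primes $t,t'>w+h+1$. Let
\[
\Sigma=(\Delta\times\Z/t)\sqcup\Xi,\qquad\text{where }|\Xi|=t'-1.
\]
Let $\Lambda_\tau(1)$ act on $\Delta\times\Z/t$ through the first factor, and trivially on $\Xi$. Let $b_1$ be the permutation which sends $(\delta,i)$ to $(\delta,i+1)$ for $\delta\neq o$, and fixes all other points. Let $b_2$ be a $t'$-cycle with support $\Xi\cup\{(o,0)\}$. These two permutations are even, and they commute with each other and with $D$. The $t-1$ points of
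\[
\Phi=\{(o,i)\mid i\neq 0\}
\]
are fixed by $D$, $b_1$ and $b_2$.

We claim that the permutation group $H$ generated by $\Lambda_\tau(1)$, $b_1$ and $b_2$ is $\Alt(\Sigma)$. It is transitive and consists of even permutations. Call two points equivalent if they are equal or if some $3$-cycle in $H$ moves both. By the elementary fact above, this is an equivalence relation, and $H$ contains the Alternating group of each class. The classes are permuted by $H$.

Put $\alpha=(o,0)$, and choose $z\in\Lambda_\tau(1)$ which moves $o$. The supports of $z$ and $b_2$ meet exactly in $\alpha$. So $zb_2z^{-1}b_2^{-1}$ is a $3$-cycle with support $\{\alpha,z\alpha,b_2\alpha\}$. Thus the class of $\alpha$ contains $z\alpha$, which is fixed by $b_2$. It also contains $b_2\alpha\in\Xi$, which is fixed by $\Lambda_\tau(1)$ and by $b_1$. So this class is stable under $H$. It is therefore all of $\Sigma$, and the claim follows.

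Now let $\nu=|\Omega|-|\Sigma|\geq 1$. Identify $\Sigma$ with a subset of $\Omega$ in such a way that $\Omega_0\subset\Phi$. Among the integers $\nu+1,\dots,\nu+w$, at least three are prime to $2pe$. At most one of them is divisible by $t$, and at most one by $t'$. So there is $1\leq j\leq w$ such that $\nu+j$ is prime to $2pett'$. Let $b_3$ be a cycle of length $\nu+j$ whose support consists of $\Omega\setminus\Sigma$ and $j$ points of $\Phi\setminus\Omega_0$. It is even, and it commutes with $D$, $b_1$ and $b_2$. The sets $b_3^i\Sigma$ cover $\Omega$, and they all contain $\Xi$. So $\Alt(\Sigma)$ and $b_3$ generate $\Alt(\Omega)$.

The image of $D$ and the elements $b_1$, $b_2$, $b_3$ lie in $\Alt(\Omega\setminus\Omega_0)$, so they commute with $u$. The orders of $b_1$, $b_2$, $b_3$ and $u$ are pairwise coprime and prime to $p$. So each of these four elements is a power of $a=b_1b_2b_3u$, and the order $M$ of $a$ is prime to $p$. Since $a$ centralizes the image of $D$, the homomorphism $\Lambda_\tau(1)\to G$ extends to $\Lambda_\tau(M)$ with $a$ in its image. This image contains $\Alt(\Omega)$ and $u$.
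\end{proof}

We turn to the classical groups.

\begin{notation}\label{not_classical}
Let $W$ be a vector space of finite dimension over a finite field. It carries either no form (the linear case), or a non-degenerate alternating or hermitian form, or a quadratic form with non-degenerate polar form. Let $\Cl(W)$ be the derived subgroup of the isometry group of $W$. The \emph{rank} of $W$ is its Witt index, and $\perp$ denotes the orthogonal direct sum. In the linear case these mean the dimension and the direct sum. The group of a summand of $W$ is regarded as a subgroup of $\Cl(W)$ acting trivially on the complementary summand.
\end{notation}

If the rank is at least $4$, then $\Cl(W)$ is one of the quasi-simple groups $\mathrm{SL}$, $\mathrm{Sp}$, $\mathrm{SU}$, $\Omega$. It is generated by two elements, since this holds for its simple quotient (\cite{Stb}). Every finite simple classical group of large dimension is the quotient of some $\Cl(W)$ by its centre. Here the odd-dimensional orthogonal groups in characteristic $2$ are counted as symplectic groups.

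\begin{lemma}\label{lem_overlap}
Let $W=W'\perp W_1\perp W_2$, where $W'$ has rank at least $4$. Then $\Cl(W)$ is generated by $\Cl(W'\perp W_1)$ and $\Cl(W'\perp W_2)$.
\end{lemma}

\begin{proof}
In the linear case, take a basis adapted to the decomposition. An elementary matrix whose two indices belong to $W_1$ and $W_2$ is a commutator of two elementary matrices each of which has an index in $W'$. This gives the result.

In the other cases, choose a hyperbolic pair $x,x'$ in $W'$. Let $U_x$ and $U_{x'}$ be the unipotent radicals of the opposite parabolic subgroups which stabilize the lines $\langle x\rangle$ and $\langle x'\rangle$. The group $\langle U_x,U_{x'}\rangle$ is normalized by the common Levi subgroup. So it is a non-central normal subgroup, and hence is all of $\Cl(W)$. The group $U_x$ is an extension of the additive group $\langle x,x'\rangle^\perp$ by a group of transvections with centre $\langle x\rangle$, which is trivial in the orthogonal case. These transvections lie in $\Cl(W')$. The subgroup $U_x\cap\Cl(W'\perp W_i)$ maps onto $\langle x,x'\rangle^\perp\cap(W'\perp W_i)$. So these two subgroups generate $U_x$. The same holds for $U_{x'}$.
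\end{proof}

\begin{theorem}\label{thm_groups}
There is an integer $n(p)$ with the following property. Let $G$ be $A_n$, or $S_n$ with $p$ odd, or $\Cl(W)$ with $\dim W=n$, where $n\geq n(p)$. Then for every type $\tau$, the group $G$ is a quotient of $\Lambda_\tau(M)$ for some $M$ prime to $p$.
\end{theorem}

\begin{proof}
For $A_n$, apply Proposition \ref{prop_criterion} with $u=1$. For $S_n$, take $u$ to be a transposition, with $e=h=2$.

Let $G=\Cl(W)$. Let $\Pi$ be a hyperbolic plane, or a line in the linear case. Write $W=\Pi^\Omega\perp W_0$, where $W_0$ is anisotropic of dimension at most $2$, and $W_0=0$ in the linear case. The group $\Alt(\Omega)$ permutes the copies of $\Pi$. It is perfect, so it lies in $\Cl(W)$. Choose three distinct primes $t_1,t_2,t_3\in\{5,7,11,13\}$ different from $p$. Choose disjoint subsets $\Omega_1$, $\Omega_2$, $\Omega_3$ of $\Omega$ of sizes $5t_1$, $5t_2$ and $2(t_3-1)$, and let $\Omega_0$ be their union.

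Put $U=\Pi^5$, and let $g_1,g_2$ generate $\Cl(U)$. For $i=1,2$, identify $\Pi^{\Omega_i}$ with $U^{t_i}$. Let $\sigma_i\in\Alt(\Omega_i)$ be the cyclic shift of the $t_i$ copies of $U$. Put
\[
\gamma_i=(g_i,1,\dots,1),\qquad u_i=\gamma_i\sigma_i\gamma_i^{-1}.
\]
Then $u_i$ has order $t_i$, and
\begin{equation}\label{eq_pair}
u_i\sigma_i^{-1}=(g_i,g_i^{-1},1,\dots,1).
\end{equation}

The space $W_0$ embeds isometrically in $\Pi^2$, because its sum with its negative is hyperbolic. So $\Pi^{\Omega_3}$ contains mutually orthogonal copies $W_1,\dots,W_{t_3-1}$ of $W_0$. Let $u_3$ permute $W_0,\dots,W_{t_3-1}$ cyclically and act trivially on the orthogonal complement of their sum. It lies in the image of the perfect group $A_{t_3}$, so $u_3\in\Cl(W)$. If $W_0=0$, then $u_3=1$.

The elements $u_1$, $u_2$, $u_3$ commute, and each is a power of $u=u_1u_2u_3$. We have $u^e=1$ for $e=t_1t_2t_3$, and $u$ centralizes $\Alt(\Omega\setminus\Omega_0)$. Both $e$ and $|\Omega_0|$ are bounded by absolute constants. By Proposition \ref{prop_criterion}, it is enough to show that the group $G'=\langle\Alt(\Omega),u\rangle$ is equal to $\Cl(W)$.

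Any three disjoint ordered $5$-element subsets of $\Omega$ define a summand $U^3$ of $W$. Conjugate (\ref{eq_pair}) by $\Alt(\Omega)$, which is $(|\Omega|-2)$-transitive. We see that $G'$ contains the elements $(g_i,g_i^{-1},1)$ and $(g_i,1,g_i^{-1})$ of $\Cl(U)^3$, for $i=1,2$. Those of the first form generate a subgroup of $\Cl(U)\times\Cl(U)\times 1$. Those of the second form generate a subgroup of $\Cl(U)\times 1\times\Cl(U)$. Both subgroups project onto the first factor. As $\Cl(U)$ is perfect, their mutual commutator subgroup is $\Cl(U)\times 1\times 1$.

Thus $G'$ contains $\Cl(\Pi^{\Omega'})$ for every $5$-element subset $\Omega'\subset\Omega$. By Lemma \ref{lem_overlap} and induction, with $W'=\Pi^4$, it contains $\Cl(\Pi^\Omega)$. This finishes the proof if $W_0=0$. Otherwise $G'$ contains $\Cl(\Pi^\Omega)=\Cl(W_0^\perp)$, and also its conjugate $\Cl(W_1^\perp)$ under $u_3$. Lemma \ref{lem_overlap}, with $W'=(W_0\perp W_1)^\perp$, now gives $G'=\Cl(W)$.
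\end{proof}

\section{Galois groups over all but finitely many curves}\label{sec_main}

The following lemma passes from the non-constant curves to all but finitely many curves.

\begin{lemma}\label{lem_finite}
Fix $g\geq 2$, a finite group $G$ and an integer $\delta\geq 1$. Say that a curve $X$ is \emph{good} if there is a connected \'etale cover $X'\to X$ of degree at most $\delta$ with $G\in\pi_A(X')$. Suppose that all non-constant curves of genus $g$, over all algebraically closed fields of characteristic $p$, are good. Then all but finitely many $k$-curves of genus $g$ are good.
\end{lemma}

\begin{proof}
By (F2), whether a curve with a level structure is good depends only on the point of $\cM$ which it defines. Let $\mathcal B$ be the closure of the set of points which are not good. Suppose that $\mathcal B$ has an irreducible component $\mathcal B_0$ of positive dimension. Its generic point is good by hypothesis. The corresponding tower of covers is defined, with its $G$-action, over a finite extension of the function field of $\mathcal B_0$. So it spreads out to a tower of \'etale covers with geometrically connected fibres, over a scheme of finite type which dominates $\mathcal B_0$. Hence all the points of a dense open subset of $\mathcal B_0$ are good. This contradicts the definition of $\mathcal B$. So $\mathcal B$ is a finite set of closed points, and each of them defines a single $k$-curve.
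\end{proof}

\begin{theorem}\label{thm_simple}
Let $G$ be one of the groups in Theorem \ref{intro_simple}, and let $g\geq 2$. Then $G\in\pi_A(X)$ for every non-constant curve $X$ of genus $g$, and for all but finitely many $k$-curves $X$ of genus $g$.
\end{theorem}

\begin{proof}
Let $X$ be non-constant, and let $\tau$ be the type given by Theorem \ref{thm_structure}. By Theorem \ref{thm_groups}, the group $G$ is a finite quotient of some $\Lambda_\tau(M)$ with $M$ prime to $p$. So $G\in\pi_A(X)$. Now apply Lemma \ref{lem_finite} with $\delta=1$.
\end{proof}

\begin{remark}
The curves of $p$-rank $0$ form a family of positive dimension in every genus $g\geq 2$, and they have no connected \'etale $\Z/p$-Galois cover. So the conclusion of Theorem \ref{thm_simple} fails for every group with a quotient of order $p$. In particular, $S_n$ has to be excluded when $p=2$.
\end{remark}

\begin{theorem}\label{thm_large}
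There is an integer $c(p)$ for which both assertions of Theorem \ref{intro_large} hold.
\end{theorem}

\begin{proof}
For each type $\tau$, the group $\Lambda_\tau(\ell)$ is an amalgam of two finite groups over a subgroup of index at least $3$ in each. So it has a free subgroup $\Lambda'_\tau$ of finite index (\cite[II.2.6]{Trees}). The rank of $\Lambda'_\tau$ is at least two, because the Euler characteristic
\[
\frac{1}{|V|}\Bigl(\frac{1}{\ell\,|C|}+\frac{1}{|N|}-1\Bigr)
\]
of $\Lambda_\tau(\ell)$ is negative. Let $c(p)$ be the largest of the finitely many indices $[\Lambda_\tau(\ell):\Lambda'_\tau]$.

Let $X$ be non-constant. By Theorem \ref{thm_structure}, the group $\pi_1(X)$ surjects onto the profinite completion of some $\Lambda_\tau(\ell)$. The closure of $\Lambda'_\tau$ in this completion is a free profinite group of rank at least two. Its inverse image in $\pi_1(X)$ proves (1).

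A subgroup of index $d-1$ in a free group of rank two is free of rank $d$. So the conclusion of (2) holds for every non-constant curve. Lemma \ref{lem_finite}, with $\delta=c(p)(d-1)$, completes the proof.
\end{proof}

\begin{remark}
The fundamental group of a connected \'etale cover of $X$ of degree $\delta$ is generated by $\delta(2g-2)+2$ elements. So for fixed $p$ and $g$, the linear dependence on $d$ in Theorem \ref{intro_large}(2) cannot be improved.
\end{remark}

\section{Towards covers with prescribed inertia}\label{sec_inertia}

Following \cite{Das}, call a pair $(H,I)$ \emph{realizable} if some connected $H$-Galois cover of $\mathbb P^1$ is \'etale over the affine line and has $I$ as an inertia group above $\infty$. Let $G=H\rtimes H'$, and let $(H,I_1),\dots,(H,I_r)$ be realizable pairs. By \cite[Proposition 9.1]{Das}, if $H'\in\pi_A(X)$, then $X$ has a connected $G$-Galois cover with inertia groups $I_1,\dots,I_r$ above any $r$ prescribed points and no other ramification. Theorem \ref{thm_simple} verifies the hypothesis on $H'$ for non-solvable groups of order divisible by $p$, and we obtain the following.

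\begin{corollary}
Let $G=H\rtimes H'$, where $H'$ is one of the groups in Theorem \ref{intro_simple}. Let $r\geq 1$, and let $I_1,\dots,I_r$ be subgroups of $H$ such that each pair $(H,I_i)$ is realizable. Then for each $g\geq 2$, all but finitely many $k$-curves $X$ of genus $g$ have the following property. For any distinct closed points $x_1,\dots,x_r\in X$, there is a connected $G$-Galois cover of $X$ which is \'etale outside these points and has $I_i$ as an inertia group above $x_i$.
\end{corollary}

Our covers are constructed on a singular closed fibre. By (F2), every \'etale cover of a constant curve is itself constant, so it has potentially good reduction. The method therefore cannot reach an individual curve over $\Fb$, and we leave the following open.

\begin{que}
Let $X$ be a curve of genus $\geq 2$ over $\Fb$. Does $\pi_A(X)$ contain $A_n$ for all large $n$? Does some open subgroup of $\pi_1(X)$ surject onto the free profinite group of rank two?
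\end{que}

\end{document}
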